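\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\title{Beating the Volume Bound in Norms without Large Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Comparing volumes shows that a bounded set in an $n$-dimensional normed space can be
split into roughly $2^n$ parts of smaller diameter, and the cube shows that this cannot
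be improved. We prove that cubes are the only obstacle to an exponential improvement:
if the space contains no good copy of $\ell_\infty^m$ and $n$ is large, then
$(2-\eps)^n$ parts suffice, where $\eps>0$ depends only on $m$. This settles the
Boltyanski--Gohberg conjecture, and Hadwiger's covering conjecture for unit balls, in all
high-dimensional subspaces of every space of finite cotype. It also gives a
characterization of finite cotype. The proof extracts a cube from a hard instance
recursively, using a new fact about convex bodies: any two subsets of relative volume
$e^{-o(n)}$ have parts of relative volume $e^{-o(n)}$ that nearly coincide after a
translation.
\end{abstract}

\section{Introduction}

Comparing volumes is the basic way to bound a covering number. Let $B$ be the unit ball
of an $n$-dimensional normed space, and let $N(K,L)$ denote the least number of
translates of $L$ that cover $K$. For fixed $R\ge1$, the volume argument covers every set
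of diameter $2R$ by $(1+R)^{n+o(n)}$ balls of radius slightly below $1$. It uses nothing
about the norm, and in $\ell_\infty^n$ it is tight for every integer $R$. The case $R=1$
underlies the classical bounds for two old problems of combinatorial geometry, Borsuk's
problem in normed spaces and Hadwiger's covering problem for symmetric
bodies~\cite{RZ97}.

We show that the volume bound can be improved by an exponential factor unless the space
contains a large cube.

\begin{definition}[Cube-free norm]
A real normed space is \emph{$m$-cube-free} if it has no $m$-dimensional subspace whose
Banach--Mazur distance from $\ell_\infty^m$ is at most $2$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $m\ge2$ and $R\ge1$ there are $\eps>0$ and $n_0$ with the following property.
Let $B$ be the unit ball of an $m$-cube-free space of dimension $n\ge n_0$. Then every set
$K$ of diameter at most $2R$ in this space satisfies
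\[
  N\big(K,(1-\eps)B\big)\le(1+R-\eps)^n .
\]
\end{theorem}

The proof, given in Section~\ref{sec:cover}, is a recursion on large subsets of one convex
body. A set $K$ for which the volume bound is nearly tight gives rise to a large set $S$,
all of whose large subsets contain two large parts that are far apart. We match pieces of
these two parts by a translation, keep one of the matched pieces, and repeat inside it.
Every translation vector is long. Because the pieces are nested, all signed sums of these
vectors are nevertheless bounded, and such vectors generate a cube.

Below we present (i) consequences for Borsuk's problem, including a bound for $\ell_p^n$
whose base does not depend on $p$; (ii) consequences for Hadwiger's problem; and (iii) the
theorem that supplies the translations.

\subsection{Borsuk's Problem in Normed Spaces}

\begin{definition}[Borsuk number]
For a finite-dimensional normed space $X$, let $b(X)$ be the least integer such that every
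subset of $X$ of diameter $1$ can be partitioned into $b(X)$ sets of diameter less than $1$.
\end{definition}

Borsuk~\cite{Bor33} asked whether $b(\ell_2^n)=n+1$, and Kahn and Kalai~\cite{KK93} showed
that the answer is negative. The study of other norms goes back to
Gr\"unbaum~\cite{Gru57}. Boltyanski and Gohberg~\cite{BG85} conjectured that $b(X)\le2^n$
for every $n$-dimensional $X$, with $\ell_\infty^n$ attaining equality; see the
survey~\cite{Zon21}. Taking $R=1$ in Theorem~\ref{thm:main} proves their conjecture for
cube-free norms in high dimension, with exponential room to spare.

\begin{corollary}\label{cor:borsuk}
For every $m\ge2$ there are $\eps>0$ and $n_0$ such that every $m$-cube-free space $X$ of
dimension $n\ge n_0$ has $b(X)\le(2-\eps)^n$.
\end{corollary}

Recall that $X$ has \emph{cotype} $q<\infty$ with constant $C$ if
$(\sum_i\|x_i\|^q)^{1/q}\le C\,\E\|\sum_i\pm x_i\|$ for all finite sequences in $X$, where
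the signs are independent and uniform. Such a space is $m$-cube-free for all $m>(2C)^q$.
Hence Corollary~\ref{cor:borsuk} applies to the subspaces of $L_p$ and of the Schatten
class $S_p$ for $1\le p<\infty$, and to the subspaces of every uniformly convex space,
under any equivalent norm. In the following sense, finite cotype is exactly the right
hypothesis.

\begin{corollary}\label{cor:cotype}
An infinite-dimensional Banach space $X$ has finite cotype if and only if there is
$\eps>0$ such that, for all large $n$, every set of diameter $1$ in an $n$-dimensional
subspace of $X$ can be partitioned into at most $(2-\eps)^n$ sets of diameter at most
$1-\eps$.
\end{corollary}

\begin{proof}
If $X$ has finite cotype, apply Theorem~\ref{thm:main} with $R=1$. Otherwise, by the
Maurey--Pisier theorem~\cite{MP76}, $X$ contains every $\ell_\infty^n$ with distortion
arbitrarily close to $1$. The images of the $2^n$ vertices of the cube, scaled to have
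diameter $1$, can thus be taken at pairwise distances greater than $1-\eps$.
\end{proof}

Table~\ref{tab:borsuk} lists earlier bounds. In Euclidean space, an exponential
improvement over $2^n$ was proved by Schramm~\cite{Sch88}, and by Bourgain and
Lindenstrauss~\cite{BL91} for covering by balls. Recently, Bikeev, Voronov and
Raigorodskii~\cite{BVR26} obtained covering bounds in $\ell_p^n$ by transferring coverings
through the Mazur map. These arguments depend on the exact shape of the unit ball, whereas
ours uses only an isomorphic condition.

For $\ell_p^n$, the value of $\eps$ supplied by Theorem~\ref{thm:main} tends to $0$ as
$p\to\infty$. In Section~\ref{sec:lp} we remove this dependence, so the exponential growth
rate of $b(\ell_p^n)$ jumps at $p=\infty$.

\begin{theorem}\label{thm:lp}
There are absolute constants $c<2$ and $n_0$ such that $b(\ell_p^n)\le c^n\ln(3p)$ for all
$1\le p<\infty$ and $n\ge n_0$.
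\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Norm & Borsuk number & Reference\\
\midrule
arbitrary & $O(2^n n\log n)$ & \cite{RZ97}\\
$\ell_\infty^n$ & exactly $2^n$ & folklore\\
$\ell_2^n$ & $(\sqrt{3/2}+o(1))^n$ & \cite{Sch88,BL91}\\
\midrule
$m$-cube-free & $(2-\eps_m)^n$ & Corollary~\ref{cor:borsuk}\\
$\ell_p^n$, $1\le p<\infty$ & $c^n\ln(3p)$ for an absolute $c<2$ & Theorem~\ref{thm:lp}\\
\bottomrule
\end{tabular}
\caption{Upper bounds on the Borsuk number in large dimension $n$.}
\label{tab:borsuk}
\end{table}

\subsection{Hadwiger's Covering Problem}

Hadwiger~\cite{Had57} conjectured that every convex body in $\R^n$ can be covered by $2^n$
smaller positive homothets of itself. For centrally symmetric bodies the volume argument
gives $O(2^nn\log n)$ homothets~\cite{RZ97}, and Tikhomirov~\cite{Tik17} proved the
conjecture in high dimension for the unit balls of $1$-symmetric norms. The improvements
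in~\cite{HSTV22,CHMT24} concern the classical bound of roughly $4^n$ for general bodies,
and they do not reach $2^n$. Taking $K=B$ in Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:hadwiger}
For every $m\ge2$ there are $\eps>0$ and $n_0$ such that the unit ball $B$ of every
$m$-cube-free space of dimension $n\ge n_0$ can be covered by at most $(2-\eps)^n$
translates of $(1-\eps)B$.
\end{corollary}

\begin{remark}
We do not prove either conjecture for all norms. Our results show that a sequence of
counterexamples of growing dimension (symmetric ones, in Hadwiger's problem) must contain
cubes of growing dimension. The same is true of any sequence that needs $(2-o(1))^n$ parts.
\end{remark}

\begin{remark}
The case $R=2$ bounds the translative kissing number of $B$, which is $3^n-1$ for the cube.
The centers of non-overlapping translates of $B$ that touch $B$ lie in $2B$ and are at
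pairwise distance at least $2$. Under the hypotheses of Theorem~\ref{thm:main}, there are
therefore at most $(3-\eps)^n$ of them.
\end{remark}

\subsection{Overlap of Large Sets}

Write $|A|$ for the volume of $A$. Suppose that two subsets of a convex body $M$ both have
volume $e^{-o(n)}|M|$. Averaging over translations makes them overlap in volume
$e^{-O(n)}|M|$, but our recursion cannot afford a constant in the exponent. The next
theorem, proved in Section~\ref{sec:overlap}, removes this loss at the price of a slight
thickening. It holds for every convex body, and the subsets need not be convex.

\begin{theorem}\label{thm:overlap}
For every $\delta\in(0,1)$ there is $\gamma=\gamma(\delta)>0$ such that the following holds
for all $n\ge n_1(\delta)$. Let $M\subset\R^n$ be a convex body, and let $A,A'\subseteq M$
be Borel sets of volume at least $e^{-\gamma n}|M|$. Then there are $v\in\R^n$ and a Borel
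set $A^*\subseteq A$ such that
\[
  |A^*|\ge e^{-\delta n}|M|
  \qquad\text{and}\qquad
  A^*+v\subseteq A'+\delta(M-M).
\]
\end{theorem}

This can be read as a stability statement for the Brunn--Minkowski inequality at the
exponential scale. The closest work we know is that of Eldan and Klartag~\cite{EK14}, who
relate such stability for convex sets to thin-shell estimates.

\section{Preliminaries}

We write $D$ for the Euclidean unit ball, $h$ for differential entropy, $I$ for mutual
information and $\KL$ for relative entropy, all with natural logarithms. A probability
measure is \emph{isotropic} if it has mean zero and identity covariance, and a convex body
is isotropic if its uniform measure is.

The Brunn--Minkowski inequality gives $|(A+A')/2|\ge\sqrt{|A||A'|}$ for nonempty
$\sigma$-compact sets. Taking $A'=-A$ yields the isodiametric inequality: in a normed space
with unit ball $B$,
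\begin{equation}\label{eq:isodiametric}
  \diam(A)\le2t\quad\Longrightarrow\quad|A|\le t^n|B|.
\end{equation}

We use four known theorems. The first is the solution of the slicing problem by Klartag and
Lehec, which builds on work of Guan~\cite{Gua24}. We state it in its equivalent form for
measures~\cite{Bal88,Kla06}.

\begin{theorem}[\cite{KL25}]\label{thm:slicing}
There is an absolute constant $C_1$ such that, for every $j$, every isotropic log-concave
density on $\R^j$ is bounded by $C_1^j$.
\end{theorem}

\begin{theorem}[{\cite[Chapter 7]{Pis89}}]\label{thm:pisier}
There is an absolute constant $C_2$ such that for every origin-symmetric convex body
$L\subset\R^n$ there is a centered ellipsoid $\cE$ with
$\max\{N(L,t\cE),N(\cE,tL)\}\le e^{C_2n/t}$ for all $t\ge1$.
\end{theorem}

\begin{theorem}[Nguyen, Wang; see~\cite{FMW16}]\label{thm:varentropy}
If $Z$ has a log-concave density $g$ on $\R^n$, then $\Var(\ln g(Z))\le n$.
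\end{theorem}

For a bounded random vector $Y$ and an independent standard Gaussian vector $G$, put
\[
  I_Y(\tau):=I(Y;\sqrt\tau\,Y+G)=h(\sqrt\tau\,Y+G)-h(G).
\]

\begin{theorem}[\cite{GSV05}]\label{thm:immse}
The derivative of $I_Y$ is $\frac12\E\|Y-\E[Y\mid\sqrt\tau\,Y+G]\|_2^2$, and it is
nonincreasing in $\tau$. Consequently, for all $\tau>0$ and $a\in\R^n$,
\[
  \E\big\|Y-\E[Y\mid\sqrt\tau\,Y+G]\big\|_2^2
  \;\le\;\frac{2I_Y(\tau)}{\tau}\;\le\;\E\|Y-a\|_2^2 .
\]
\end{theorem}

Finally, we need the usual greedy passage from fractional to integral coverings; see,
e.g.,~\cite{Nas16}.

\begin{lemma}\label{lem:greedy}
Let $K$ have diameter at most $2R$ in an $n$-dimensional space with unit ball $B$, and let
$r,\theta>0$ and $0<\alpha\le1$. Suppose that for every nonempty finite $P\subseteq K$, some
translate of $rB$ contains at least an $\alpha$ fraction of $P$. Then
\[
  N\big(K,(r+\theta)B\big)\le1+\alpha^{-1}n\ln(1+4R/\theta).
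\]
\end{lemma}

\begin{proof}
Since $K$ lies in a ball of radius $2R$, it has a $\theta$-net of size at most
$(1+4R/\theta)^n$. Repeatedly apply the hypothesis to the uncovered points of the net.
After $t$ rounds at most $e^{-\alpha t}(1+4R/\theta)^n$ points remain. When none remain,
enlarge each radius by $\theta$.
\end{proof}

\section{Overlap of Large Sets}\label{sec:overlap}

This section proves Theorem~\ref{thm:overlap}, along the following lines. Put $M$ in
isotropic position. We find a radius $r_*$ with two properties: every large subset of $M$
has a large part inside some Euclidean ball of radius just above $r_*$, and no large subset
of $M$ fits in a ball of radius just below $r_*$. Take such parts of $A$ and $A'$ and align
the centers of their balls. If the aligned parts were far from each other, then their
midpoints would form a large set inside a ball that is too small. This use of midpoints is
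familiar from the proof of concentration of measure in~\cite{ABV98}.

The radius $r_*$ exists because a Gaussian channel reveals nearly the same amount of
information about every large subset of $M$. This is the content of the first lemma, a
consequence of the concentration of information for log-concave
measures~\cite{BM11,FMW16}.

\begin{lemma}\label{lem:information}
Let $M\subset\R^n$ be a convex body and let $A\subseteq M$ be a Borel set with
$|A|\ge e^{-\gamma n}|M|$, where $0<\gamma\le1/4$. If $Y_A$ and $Y_M$ are uniform on $A$ and
on $M$, then for all $\tau>0$,
\[
  |I_{Y_A}(\tau)-I_{Y_M}(\tau)|\le4\sqrt\gamma\,n .
\]
\end{lemma}

\begin{proof}
Let $Z_A=\sqrt\tau\,Y_A+G$ and $Z_M=\sqrt\tau\,Y_M+G$. By data processing,
$\KL(Z_A\|Z_M)\le\ln(|M|/|A|)\le\gamma n$. The density $g$ of $Z_M$ is positive and
log-concave. Put $\psi(s)=\ln\int g^s$, so that $\psi(1)=0$ and $\psi'(1)=-h(Z_M)$.
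Theorem~\ref{thm:varentropy}, applied to the density proportional to $g^s$, gives
$\psi''(s)\le n/s^2$. Hence for $|\lambda|\le1/2$,
\[
  \ln\E\,e^{-\lambda\ln g(Z_M)}=\psi(1-\lambda)\le\lambda h(Z_M)+2n\lambda^2 .
\]
Let $H=-\E\ln g(Z_A)$. The variational formula for relative entropy now yields
\[
  \lambda H\le\gamma n+\lambda h(Z_M)+2n\lambda^2 .
\]
Choosing $\lambda=\pm\sqrt\gamma$ gives $|H-h(Z_M)|\le3\sqrt\gamma\,n$. The lemma follows
because $h(Z_A)=H-\KL(Z_A\|Z_M)$.
\end{proof}

The midpoint argument leaves an error that is small in the Euclidean norm. The second lemma
converts it into an error that is small relative to $M-M$. Estimates of this kind were
derived from volumes of projections by Giannopoulos and E.~Milman~\cite{GM14}, and we
include a proof of the form that we need.

\begin{lemma}\label{lem:smallball}
For every $\delta\in(0,1)$ there is $\rho\in(0,1]$ such that every isotropic convex body
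$M\subset\R^n$ satisfies $N\big(\rho\sqrt n\,D,\;\delta(M-M)\big)\le e^{\delta n}$.
\end{lemma}

\begin{proof}
Let $L=M-M$, and let $\cE$ be the ellipsoid from Theorem~\ref{thm:pisier}, with semi-axes
$a_1\le\dots\le a_n$. Fix $j$, and let $\Pi$ be the orthogonal projection onto the span of
the first $j$ axes. The image under $\Pi$ of the uniform measure on $M$ is isotropic and
log-concave. By Theorem~\ref{thm:slicing}, the $j$-dimensional volume of $\Pi L$ is thus at
least $C_1^{-j}$. On the other hand, the Euclidean unit ball of $\R^j$ has volume at most
$(5/\sqrt j)^j$, so Theorem~\ref{thm:pisier} with $t=n/j$ gives
\[
  C_1^{-j}\le|\Pi L|\le e^{C_2j}\Big(\frac{n}{j}\,a_j\cdot\frac5{\sqrt j}\Big)^j .
\]
Therefore $n/a_j^2\le C_3(n/j)^3$ for an absolute constant $C_3$.

Let $s\in(0,1)$. Apply $(x+y)^2\le(1+s)x^2+(1+1/s)y^2$ to support functions. This shows
that $\cE+s\sqrt n\,D$ lies in an ellipsoid with semi-axes $\sqrt{(1+s)(a_j^2+sn)}$. By the
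standard packing argument,
\[
  \ln N(s\sqrt n\,D,2\cE)\le\ln\frac{|\cE+s\sqrt n\,D|}{|\cE|}
  \le\frac n2\Big(s+\int_0^1\ln\big(1+C_3su^{-3}\big)\,du\Big)=:n\,\omega(s),
\]
and $\omega(s)\to0$ as $s\to0$. Consequently
$N(s\sqrt n\,D,2tL)\le e^{(\omega(s)+C_2/t)n}$ for $t\ge1$. Choose $s$ and $t$, depending
only on $\delta$, with $\omega(s)+C_2/t\le\delta$, and take $\rho=\delta s/(2t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
The statement is affinely invariant, so we may assume that $M$ is isotropic. Let $\rho$ be
given by Lemma~\ref{lem:smallball} for $\delta/2$, and set
\[
  \zeta=\frac{\rho^2}{20},\qquad J=\lceil1/\zeta\rceil,\qquad
  \tau_0=1,\qquad\tau_{i+1}=\frac{\delta\zeta^3\tau_i^2}{256},\qquad
  \gamma=\Big(\frac{\zeta\tau_J}{8}\Big)^2 .
\]
All these numbers depend only on $\delta$. By Theorem~\ref{thm:immse}, the numbers
$V_i=2I_{Y_M}(\tau_i)/(\tau_in)$ lie in $[0,1]$. Hence $V_{i+1}\le V_i+\zeta$ for some
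$0\le i<J$. Fix this $i$, and write
\[
  V=V_i,\qquad\tau=\tau_{i+1},\qquad\kappa=4\tau/\zeta=\delta\zeta^2\tau_i^2/64 .
\]
The radius $r_*$ of the outline is $\sqrt{Vn}$.

\begin{claim}\label{clm:lower}
If $T\subseteq M$ is Borel and $|T|\ge e^{-\kappa n}|M|$, then
$\sup_{x\in T}\|x-a\|_2^2\ge(V-\zeta)n$ for every $a\in\R^n$.
\end{claim}

\begin{proof}
By Theorem~\ref{thm:immse} and Lemma~\ref{lem:information}, the supremum is at least
\[
  2I_{Y_T}(\tau_i)/\tau_i\ge\big(V-8\sqrt\kappa/\tau_i\big)n\ge(V-\zeta)n .\qedhere
\]
\end{proof}

\begin{claim}\label{clm:upper}
Let $n$ be large. If $T\subseteq M$ is Borel and $|T|\ge e^{-\gamma n}|M|$, then there are a
compact set $T_1\subseteq T$ and a point $a$ such that $|T_1|\ge2e^{-\kappa n}|M|$ and
$\|x-a\|_2^2\le(V+3\zeta)n$ for all $x\in T_1$.
\end{claim}

\begin{proof}
Let $Y$ be uniform on $T$, let $Z=\sqrt\tau\,Y+G$, and let $a(Z)=\E[Y\mid Z]$. By
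Theorem~\ref{thm:immse} and Lemma~\ref{lem:information},
\[
  \E\|Y-a(Z)\|_2^2\le2I_Y(\tau)/\tau\le\big(V_{i+1}+8\sqrt\gamma/\tau\big)n\le(V+2\zeta)n .
\]
In particular $I(Y;Z)\le\tau n$. By Markov's inequality, the event
$\|Y-a(Z)\|_2^2\le(V+3\zeta)n$ has probability at least $\zeta/(V+3\zeta)\ge\zeta/2$. Let
$q$ be the probability of the same event when $Y$ and $Z$ are drawn independently from
their marginals. Data processing for the indicator of this event gives
\[
  \tfrac\zeta2\ln\tfrac1q-\ln2\le I(Y;Z)\le\tau n ,
\]
that is, $q\ge4^{-1/\zeta}e^{-\kappa n/2}$. For some $z$, the ball of squared radius
$(V+3\zeta)n$ around $a(z)$ thus contains at least a $q$ fraction of $T$. Since
$\gamma\le\kappa/4$, we have $q|T|>2e^{-\kappa n}|M|$ when $n$ is large in terms of
$\delta$. Inner regularity provides a compact $T_1$.
\end{proof}

Apply Claim~\ref{clm:upper} to $A$ and to $A'$, obtaining compact sets $A_1,A_1'$ and
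centers $a,a'$. Consider the points of $A_1$ that remain far from $A_1'$ once the centers
are aligned,
\[
  A_2=\big\{x\in A_1:\ x-a+a'\notin A_1'+\rho\sqrt n\,D\big\}.
\]
Suppose that $|A_2|\ge|A_1|/2$. The set $T=(A_2+A_1')/2$ is $\sigma$-compact, it is
contained in $M$ by convexity, and $|T|\ge e^{-\kappa n}|M|$ by the Brunn--Minkowski
inequality. For $x\in A_2$ and $x'\in A_1'$, the parallelogram identity gives
\begin{align*}
  \Big\|\frac{x+x'}2-\frac{a+a'}2\Big\|_2^2
  &=\frac{\|x-a\|_2^2+\|x'-a'\|_2^2}2-\frac{\|(x-a)-(x'-a')\|_2^2}4\\
  &\le\Big(V+3\zeta-\frac{\rho^2}4\Big)n=(V-2\zeta)n .
\end{align*}
This contradicts Claim~\ref{clm:lower}. Hence
$|A_1\setminus A_2|\ge e^{-\kappa n}|M|\ge e^{-\delta n/2}|M|$.

By the choice of $\rho$, the ball $\rho\sqrt n\,D$ is covered by at most $e^{\delta n/2}$
sets of the form $w+\delta(M-M)$. For one of these vectors $w$, the compact set
\[
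  A^*=\big\{x\in A_1:\ x-a+a'-w\in A_1'+\delta(M-M)\big\}
\]
has volume at least $e^{-\delta n}|M|$. The theorem holds with $v=a'-a-w$.
\end{proof}

\section{Covering in Cube-Free Norms}\label{sec:cover}

We now turn to Theorem~\ref{thm:main}. If $K$ is hard to cover, then it carries a measure
that gives very little mass to every ball of radius slightly below $1$. Adding uniform
noise from such a ball spreads this measure almost evenly over a convex body $M$. We show
that every reasonably likely subset of $M$ has two reasonably likely parts that are far
apart. Alternating this step with Theorem~\ref{thm:overlap} produces the vectors of a cube
one at a time, in the manner of Szemer\'edi's cube lemma~\cite{Sze69}.

Throughout this section, $\Delta=2R+2$, $0<\eps\le1/64$ and $r=1-2\eps$, so that
$1/r\le e^{4\eps}$. Suppose that $K$ is compact and convex with $\diam(K)\le2R$, and that
$\mu$ is a probability measure on $K$ satisfying
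\begin{equation}\label{eq:hard}
  \mu(z+rB)\le\big((1+R)r\big)^{-n}\qquad\text{for all }z\in\R^n .
\end{equation}
Let $\xi\sim\mu$, let $U$ be uniform on $B$ and independent of $\xi$, and put
\[
  W=\xi+rU,\qquad M=K+rB .
\]
Then $M$ is a convex body of diameter at most $\Delta$, and $|M|\le(1+R)^n|B|$ by
\eqref{eq:isodiametric}. The density $f$ of $W$ vanishes outside $M$ and satisfies
\begin{equation}\label{eq:density}
  f(z)=\frac{\mu(z+rB)}{r^n|B|}\le\frac{e^{8\eps n}}{|M|}.
\end{equation}

\begin{lemma}\label{lem:split}
Let $32\eps\le\eta\le1/2$ and $n\ge1/\eta$. Every Borel set $A\subseteq M$ with
$\Pr[W\in A]\ge2e^{-\eta n/8}$ has Borel subsets $A^-$ and $A^+$ such that
$\Pr[W\in A^\pm]\ge e^{-2\Delta\eta n}$, and $\|x-y\|\ge1/8$ for all $x\in A^-$ and
$y\in A^+$.
\end{lemma}

The idea is to shift a random ball around $\xi$ slightly toward the barycenter of $A$. The
shifted center ranges over a smaller volume, so by \eqref{eq:hard} the ball must usually
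miss $\xi$. A linear functional that certifies the miss depends only weakly on $W$, and
therefore a single functional cuts off a substantial part of $A$.

\begin{proof}
Let $b=\E[W\mid W\in A]\in M$, and let $s=r-\eta/4$, so that $s\ge1-\eta/2\ge3/4$. Take $U'$
uniform on $B$ and independent of $(\xi,U)$, and define
\[
  Z=sU'+\eta(b-W).
\]
Given $(\xi,U)$, the density of $Z$ is at most $1/(s^n|B|)$.

We first show that $\|Z\|\le r$ is unlikely. Given $U=u$, the point $\xi+Z$ lies in
\[
  T_u=(1-\eta)K+sB+\eta(b-ru),
\]
and $|T_u|\le((1-\eta)R+s)^n|B|$ by \eqref{eq:isodiametric}. Integrating over the value $z$
of $\xi+Z$ and using \eqref{eq:hard},
\[
  \Pr\big[\|Z\|\le r\mid U=u\big]\le\frac1{s^n|B|}\int_{T_u}\mu(z+rB)\,dz
  \le r^{-n}\Big(\frac{1+R(1-\eta)/s}{1+R}\Big)^n .
\]
Since $(1-\eta)/s\le1-\eta/2$ and $R\ge1$, the right-hand side is at most
$e^{4\eps n}(1-\eta/4)^n\le e^{-\eta n/8}$. Therefore
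\begin{equation}\label{eq:miss}
  \Pr\big[W\in A,\ \|Z\|>r\big]\ge e^{-\eta n/8}.
\end{equation}

For $z\in\R^n$, choose measurably a linear functional $\varphi_z$ of norm one with
$\varphi_z(z)=\|z\|$. If $\|Z\|>r$, then $\eta\,\varphi_Z(b-W)>r-s$, that is,
$\varphi_Z(b-W)>1/4$. Moreover, $Z$ always lies in $(s+\Delta\eta)B$. The bound on its
conditional density therefore gives
\begin{align*}
  \Pr\big[W\in A,\ \|Z\|>r\big]
  &\le\frac1{s^n|B|}\int_{(s+\Delta\eta)B}\Pr\big[W\in A,\ \varphi_z(b-W)>\tfrac14\big]\,dz\\
  &\le e^{4\Delta\eta n/3}\sup_{\|\varphi\|=1}\Pr\big[W\in A,\ \varphi(b-W)>\tfrac14\big].
\end{align*}
Compare this with \eqref{eq:miss}. As $1/8+4\Delta/3<2\Delta$, there is a functional
$\varphi$ of norm one for which
\[
  A^-=\{x\in A:\ \varphi(b-x)>1/4\}
\]
satisfies $\Pr[W\in A^-]\ge e^{-2\Delta\eta n}$.

Let $A^+=\{x\in A:\ \varphi(b-x)\le1/8\}$, which is at distance at least $1/8$ from $A^-$.
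Given $W\in A$, the variable $\varphi(b-W)$ has mean zero and is at least $-\Delta$. Hence
$\Pr[W\in A^+\mid W\in A]\ge1/(8\Delta+1)$. Since $\eta n\ge1$ and $\Delta\ge4$, we conclude
that $\Pr[W\in A^+]\ge2e^{-\eta n/8}/(8\Delta+1)\ge e^{-2\Delta\eta n}$.
\end{proof}

Cube-freeness enters only through James's blocking argument~\cite{Jam64}.

\begin{lemma}\label{lem:james}
Let $u_1,\dots,u_k$ be vectors of norm at least $1$ in an $m$-cube-free space, where
$k=m^l$ and $l\ge1$. Then some signed sum $\sum_j\pm u_j$ has norm at least $(4/3)^l$.
\end{lemma}

\begin{proof}
Let $l=1$, and suppose that all signed sums have norm at most $4/3$. By convexity,
$\|\sum_ja_ju_j\|\le\frac43\|a\|_\infty$ for all $a\in\R^m$. If $|a_i|=\|a\|_\infty$, then
also
\[
  \Big\|\sum_ja_ju_j\Big\|\ge\|2a_iu_i\|-\Big\|a_iu_i-\sum_{j\ne i}a_ju_j\Big\|
  \ge\tfrac23\|a\|_\infty ,
\]
which contradicts cube-freeness. For $l>1$, divide the vectors into $m$ blocks of size
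$m^{l-1}$. By induction each block has a signed sum of norm at least $(4/3)^{l-1}$. Apply
the case $l=1$ to these $m$ sums, suitably scaled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $l$ with $(4/3)^l>10(\Delta+1)$, and let $k=m^l$. With $\gamma(\cdot)$ as in
Theorem~\ref{thm:overlap}, define parameters backwards by
\[
  \delta_k=\frac1{40\Delta k},\qquad
  \eta_j=\frac{\min\{\delta_j,\gamma(\delta_j)\}}{3\Delta},\qquad
  \delta_{j-1}=\frac{\eta_j}{16}\qquad(j=k,\dots,1),
\]
and set $\eps=\delta_0/10$. Then $32\eps\le\eta_j\le1/2$ and $\delta_j\le\delta_k$ for all
$j$. The parameters depend only on $m$ and $R$, and we take $n$ large in terms of them.

Passing to the closed convex hull preserves the diameter, so we may assume that $K$ is
compact and convex. Suppose that $N(K,(1-\eps)B)>(1+R-\eps)^n$. For large $n$,
\[
  1+\big((1+R)r\big)^n\,n\ln(1+4R/\eps)\le(1+R-\eps)^n .
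\]
Thus the hypothesis of Lemma~\ref{lem:greedy} fails for $\theta=\eps$ and
$\alpha=((1+R)r)^{-n}$. In other words, the uniform measure $\mu$ on some finite subset of
$K$ satisfies \eqref{eq:hard}. Define $W$, $M$ and $f$ as above, and let
\[
  S=\big\{z\in M:\ f(z)\ge1/(2|M|)\big\}.
\]
Then $\Pr[W\in S]\ge1/2$, so \eqref{eq:density} gives
$|S|\ge\frac12e^{-8\eps n}|M|\ge e^{-\delta_0n}|M|$.

We construct Borel sets $S=A_0\supseteq A_1\supseteq\dots\supseteq A_k$ and vectors
$v_1,\dots,v_k$ such that
\begin{equation}\label{eq:invariant}
  |A_j|\ge e^{-\delta_jn}|M|,\qquad\|v_j\|\ge\tfrac1{10},\qquad
  A_j+v_j\subseteq A_{j-1}+\tfrac1{40k}B .
\end{equation}
Suppose that $A_{j-1}$ has been constructed. Since it is contained in $S$,
\[
  \Pr[W\in A_{j-1}]\ge\tfrac12e^{-\eta_jn/16}\ge2e^{-\eta_jn/8}.
\]
Lemma~\ref{lem:split} with $\eta=\eta_j$ gives sets $A^-,A^+\subseteq A_{j-1}$ at distance
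at least $1/8$ from each other. By \eqref{eq:density},
\[
  |A^\pm|\ge e^{-(8\eps+2\Delta\eta_j)n}|M|\ge e^{-3\Delta\eta_jn}|M|
  \ge e^{-\gamma(\delta_j)n}|M| .
\]
Theorem~\ref{thm:overlap} now provides a vector $v_j$ and a Borel set $A_j\subseteq A^-$ of
volume at least $e^{-\delta_jn}|M|$ with
\[
  A_j+v_j\subseteq A^++\delta_j(M-M)\subseteq A^++\tfrac1{40k}B .
\]
As $A_j$ is a nonempty subset of $A^-$, this forces $\|v_j\|\ge\frac18-\frac1{40}=\frac1{10}$.
Thus \eqref{eq:invariant} holds for $j$.

Fix $x\in A_k$ and $Q\subseteq\{1,\dots,k\}$. Using \eqref{eq:invariant} and the nesting of
the sets, downward induction on $j$ shows that
\[
  x+\sum_{i\in Q,\ i>j}v_i\ \in\ A_j+\frac{k-j}{40k}\,B .
\]
In particular, $x+\sum_{i\in Q}v_i\in M+\frac1{40}B$. Subtracting the same relation for the
complement of $Q$, we find that every signed sum of $v_1,\dots,v_k$ has norm at most
$\Delta+1$. Lemma~\ref{lem:james}, applied to the vectors $10v_j$, gives
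$(4/3)^l\le10(\Delta+1)$. This contradicts the choice of $l$.
\end{proof}

\section{A Uniform Bound for $\ell_p$}\label{sec:lp}

It remains to prove Theorem~\ref{thm:lp}. Bounded values of $p$ are covered by
Theorem~\ref{thm:main}. For large $p$ we apply the volume argument to only some of the
coordinates, and use a fixed center in the others. Each omitted coordinate saves a constant
factor, while the radius has to shrink only by a factor of $2^{1/p}$.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Let $p_0=10^8$. The spaces $\ell_p$ with $1\le p\le p_0$ have cotype $p_0$ with a common
constant, so Corollary~\ref{cor:borsuk} handles all of them at once. Assume that $p>p_0$,
and let $K\subset\ell_p^n$ have diameter $2$.

Let $\xi,\xi'$ be independent uniform points of a nonempty finite set $P\subseteq K$. For
each coordinate $i$, let $a_i$ be the least number with $\Pr[\xi_i\le a_i]\ge1/100$, and let
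$b_i$ be the greatest number with $\Pr[\xi_i\ge b_i]\ge1/100$. Then $a_i\le b_i$ and
$\Pr[\xi_i\notin[a_i,b_i]]\le1/50$. Writing $w_i=(b_i-a_i)/2$, we have
\[
  2^p\ge\E\|\xi-\xi'\|_p^p\ge10^{-4}\sum_i(2w_i)^p .
\]
Hence at most $n/100$ coordinates have $w_i^p>10^6/n$. For $x\in P$, let
\[
  F(x)=\big\{i:\ w_i^p\le10^6/n\ \text{ and }\ x_i\in[a_i,b_i]\big\}.
\]
The expected number of coordinates outside $F(\xi)$ is at most $0.03n$. So for at least
half of the points $x\in P$, the set $F(x)$ has at least $0.9n$ elements.

Put $\beta=10^{-7}$ and $s=\lfloor\beta n\rfloor$. For each such $x$, a uniformly random set
of $s$ coordinates is contained in $F(x)$ with probability at least $0.8^s$. Thus there is a
set $T$ of $s$ coordinates for which $P'=\{x\in P:\ T\subseteq F(x)\}$ contains at least a
$0.8^s/2$ fraction of $P$. Every $x\in P'$ satisfies
\[
  \sum_{i\in T}\Big|x_i-\frac{a_i+b_i}2\Big|^p\le10^6\beta=\frac1{10}.
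\]

Let $K'$ be the projection of $K$ onto the other $n-s$ coordinates, let $B'$ be the unit
ball of $\ell_p^{n-s}$, and choose $z$ uniformly in $\overline{K'}+2^{-1/p}B'$. By
\eqref{eq:isodiametric}, each point of $K'$ is within distance $2^{-1/p}$ of $z$ with
probability at least $(1+2^{1/p})^{-(n-s)}\ge2^{s-n-n/p}$. Combine a suitable $z$ with the
midpoints $(a_i+b_i)/2$ for $i\in T$. We obtain a ball in $\ell_p^n$ of radius
$(\frac1{10}+\frac12)^{1/p}\le1-\frac2{5p}$ that contains a fraction of $P$ of at least
\[
  \tfrac12\,1.6^{\,s}\,2^{-n-n/p}\ge\tfrac14\,1.4^{\,\beta n}\,2^{-n}.
\]
By Lemma~\ref{lem:greedy} with $\theta=1/(5p)$, the set $K$ is covered by at most
\[
  1+4\,\big(2\cdot1.4^{-\beta}\big)^n\,n\ln(1+20p)
\]
balls of radius $1-1/(5p)$. For any fixed $c>2\cdot1.4^{-\beta}$, this is at most
$c^n\ln(3p)$ once $n$ exceeds a constant that does not depend on $p$.
\end{proof}

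\section{Future Directions}

\paragraph{Dependence on the cube.}
The value of $\eps$ in Theorem~\ref{thm:main} is extremely small, because the function
$\gamma(\cdot)$ is iterated a number of times that is polynomial in $m$. Can $\eps$ be
taken polynomial in $1/m$?

\paragraph{Norms with large cubes.}
Our argument does not address the two conjectures for norms that contain large cubes. A
natural next step is to determine whether $b(X)\ge(2-o(1))^n$ forces a cube whose dimension
is a fixed power of $n$.

\paragraph{The best base for $\ell_p$.}
We made no attempt to optimize $c$ in Theorem~\ref{thm:lp}. What is the supremum of
$\limsup_nb(\ell_p^n)^{1/n}$ over finite $p$?

\paragraph{Non-symmetric bodies.}
Theorem~\ref{thm:overlap} needs no symmetry, but Lemma~\ref{lem:split} starts from the
volume bound for a symmetric ball. Does Corollary~\ref{cor:hadwiger} extend to every convex
body $K$ such that $K-K$ is the unit ball of an $m$-cube-free norm?

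\end{document}
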